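\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{step}{Step}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\ch}{ch}
\title{\bf Derived equivalences and\\ Hodge structures of fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the derived invariance of Hodge numbers for smooth projective varieties of any dimension whose pluricanonical morphisms have fibers of dimension at most three. This includes flat Iitaka fibrations in Calabi--Yau threefolds, with arbitrary singular fibers. In fact the rational Hodge structures are isomorphic in each degree. We also treat Albanese morphisms, and fibrations of relative dimension four whose fibers are irreducible in codimension one.
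\end{abstract}

\section{Introduction}

This paper concerns the conjecture, usually attributed to Kontsevich, that smooth complex projective varieties $X$ and $Y$ with $D(X)\cong D(Y)$ have the same Hodge numbers. Orlov's conjecture on motives \cite{Or} predicts more precisely that
\begin{equation}\label{goal}
H^k(X,\Q)\cong H^k(Y,\Q)\quad\mbox{as Hodge structures, for every }k.
\end{equation}
The difficulty is that an equivalence acts on cohomology by an isomorphism which mixes the degrees.

Popa and Schnell \cite{PS} proved the invariance of $h^{1,0}$, and hence of all Hodge numbers in dimension at most three. Abuaf \cite{Ab1,Ab2} proved the invariance of several further Hodge numbers, using in \cite{Ab1} the signature of the Mukai pairing on each Hochschild diagonal. The conjecture holds for hyperk\"ahler varieties by Taelman \cite{Ta}. The numbers $h^{0,q}$ are invariant for varieties of maximal Albanese dimension by Caucci and Pareschi \cite{CP}. If $\omega_X$ or $\omega_X^{-1}$ is big, Kawamata \cite{Ka} showed that $X$ and $Y$ are $K$-equivalent, so their Hodge numbers agree by motivic integration.

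For intermediate Kodaira dimension, $X$ and $Y$ need not be birational. If $\omega_X$ is semiample, they are Calabi--Yau fibrations over a common base, and their generic fibers are derived equivalent. When these fibers are threefolds, no classification of the equivalences or of the degenerate fibers is available. Our first result needs neither.

\begin{thm}\label{main1}
Let $X$ and $Y$ be smooth complex projective varieties with $D(X)\cong D(Y)$. Define morphisms $f_0$ on $X$ and $g_0$ on $Y$ in one of the following ways.
\begin{itemize}
\item[(a)] Assume that $\omega_X^{m}$ is globally generated for some integer $m\ne0$. Then so is $\omega_Y^m$, and we take the morphisms defined by these line bundles.
\item[(b)] Assume that $\Aut^0(X)$ is affine, and take the Albanese morphisms.
\item[(c)] Assume both conditions, and take the products of the morphisms in (a) and (b).
\end{itemize}
If all the fibers of $f_0$ and $g_0$ have dimension at most three, then (\ref{goal}) holds. In particular $h^{p,q}(X)=h^{p,q}(Y)$ for all $p,q$.
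\end{thm}

We deduce this from a statement over an arbitrary base, which also allows larger fibers. By a \textit{fibration} we mean a surjective morphism with connected fibers from a smooth projective variety onto a normal projective variety.

\begin{defi}\label{mild}
Let $f\colon X\to B$ be a fibration, $n=\dim X$ and $d=n-\dim B$. We call $f$ \emph{mild} if $d\le4$ and, for every irreducible closed subset $T\subsetneq B$, the fiber $X_b$ over a general point $b\in T$ satisfies one of the following:
\begin{itemize}
\item[(i)] $2\dim X_b+\dim T\le n+2$.
\item[(ii)] $d=4$, $T$ is a divisor, and $X_b$ is irreducible.
\end{itemize}
\end{defi}

For example, an equidimensional fibration with $d=4$ is mild if its fibers are irreducible outside a subset of codimension two. For $d=3$, fibers of dimension $k\ge4$ are allowed in codimension at least $2k-5$.

\begin{thm}\label{main2}
Let $f\colon X\to B$ and $g\colon Y\to B$ be mild fibrations. Assume that there is an equivalence $D(X)\to D(Y)$ whose kernel is set-theoretically supported on $X\times_BY$. Then (\ref{goal}) holds. Moreover the graded pieces of the perverse filtrations of $f$ and $g$ on $H^k$ are isomorphic Hodge structures.
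\end{thm}

The method is as follows. The equivalence commutes with the cup product by an ample class on $B$. The primitive parts of this nilpotent operator are therefore derived invariants, and so are the forms which the Mukai pairing induces on them. Each primitive part behaves like the cohomology of a variety of small dimension, and we recover its grading from its dimension and its signature.

When $B$ is a point, this is a signature argument of the kind used in \cite{Ab1}, and we claim no novelty for that case. What is new is the passage to primitive parts, which replaces a bound on $\dim X$ by a bound on the fibers. It rests on the Hodge theory of maps due to de Cataldo and Migliorini \cite{dCM}.

We do not prove the conjecture in general. In particular we have to impose the condition on the fibers on both $f$ and $g$, since we do not know whether it is a derived invariant.

\subsection*{Notations and Conventions}
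Varieties are irreducible, and are defined over $\C$ unless they are generic fibers. We write $D(X)$ for the bounded derived category of coherent sheaves. The projections from $X\times Y$ are $p_X$ and $p_Y$. All Hodge structures are rational and polarizable, so they form a semisimple category.

\section{Fourier--Mukai equivalences over a base}

In this section $\Phi\colon D(X)\to D(Y)$ is an equivalence between smooth projective varieties. By Orlov's theorem it has a kernel $\cE\in D(X\times Y)$. Let $Z$ be the support of $\cE$, with its reduced structure. We use the following facts from \cite[Chapters 4--6]{Hu}.
\begin{itemize}
\item We have $\dim X=\dim Y=:n$. The maps $Z\to X$ and $Z\to Y$ are surjective with connected fibers. The kernel of $\Phi^{-1}$ also has support $Z$.
\item Convolution with $\cE$ gives equivalences from $D(X\times X)$ and from $D(Y\times Y)$ to $D(X\times Y)$. Both take $\cO_\Delta$ to $\cE$.
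\item There is an isomorphism
\begin{equation}\label{serre}
\cE\otimes p_X^*\omega_X\cong \cE\otimes p_Y^*\omega_Y .
\end{equation}
\end{itemize}
Given morphisms from $X$ and $Y$ to a variety $B$, we say that $\Phi$ is \textit{over} $B$ if $Z\subset X\times_BY$.

\subsection*{Construction of the base}
The next lemma is essentially known; see \cite{To1,Lo,LO}. We include a proof in the form we need.

\begin{lem}\label{base}
In each case of Theorem \ref{main1}, the targets of $f_0$ and $g_0$ can be identified with a projective variety $B_0$ so that $\Phi$ is over $B_0$.
\end{lem}
\textit{Proof}.
(a) By convolution, the maps
$$H^0(\omega_X^m)\to\Hom(\cE,\cE\otimes p_X^*\omega_X^m),\qquad
H^0(\omega_Y^m)\to\Hom(\cE,\cE\otimes p_Y^*\omega_Y^m)$$
are bijective. Thus (\ref{serre}) gives a linear isomorphism $s\mapsto s'$ from $H^0(\omega_X^m)$ to $H^0(\omega_Y^m)$, which identifies the morphisms $1_{\cE}\otimes s$ and $1_{\cE}\otimes s'$.

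At a point $(x,y)\in Z$ the derived fiber of $\cE$ is non-zero. Restricting the two morphisms to this fiber, we see that $s(x)=0$ if and only if $s'(y)=0$. Since $Z\to Y$ is surjective, $\omega_Y^m$ is globally generated. Moreover $x$ and $y$ define the same hyperplane of sections, that is, $f_0(x)=g_0(y)$.

(b) By Rouquier's theorem, conjugation by $\Phi$ is an isomorphism of algebraic groups
$$\Aut^0(X)\times\Pic^0(X)\cong\Aut^0(Y)\times\Pic^0(Y);$$
see \cite{PS}. Since $\Aut^0(X)$ is affine, the abelian variety $\Pic^0(Y)$ is mapped into $\Pic^0(X)$. The two have the same dimension by \cite{PS}. Hence there is an isomorphism $\varphi\colon\Pic^0(X)\to\Pic^0(Y)$ such that
$$\cE\otimes p_X^*\alpha\cong\cE\otimes p_Y^*\varphi(\alpha)\qquad(\alpha\in\Pic^0(X)).$$
We identify $\Alb(X)$ and $\Alb(Y)$ by the dual of $\varphi$.

Let $\Gamma\to Z$ be a morphism from a smooth projective curve. Some cohomology sheaf of the derived pull-back of $\cE$ to $\Gamma$ has rank $r>0$. Taking its determinant, we find that $p_X^*\alpha\otimes p_Y^*\varphi(\alpha)^{-1}$ is $r$-torsion on $\Gamma$ for every $\alpha$. As $\Pic^0(X)$ is connected, this line bundle is trivial on $\Gamma$. Dually, $f_0p_X-g_0p_Y$ is constant on $\Gamma$. Since $Z$ is projective and connected, this difference is constant on $Z$, and we remove the constant by a translation.

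Case (c) follows from (a) and (b). $\quad\square$

\begin{lem}\label{stein}
Assume that $\Phi$ is over a projective variety $B_0$. Let $X\to B_X\to B_0$ and $Y\to B_Y\to B_0$ be the Stein factorizations. Then $B_X$ and $B_Y$ can be identified with one variety $B$ so that $\Phi$ is over $B$.
\end{lem}
\textit{Proof}.
Let $G\subset B_X\times B_Y$ be the reduced image of $Z$. The map $Z\to B_X$ is proper and surjective with connected fibers. Each of its fibers is mapped into a fiber of the finite morphism $B_Y\to B_0$, hence to a point. Thus $G\to B_X$ is proper and bijective. Since $B_X$ is normal and the characteristic is zero, it is an isomorphism. The same holds for $G\to B_Y$. $\quad\square$

\subsection*{Localization to the generic fiber}
The following proposition is needed only in relative dimension four. Its proof uses the device of Toda \cite[Lemma 5.3]{To2}: a function which vanishes on the support of an object acts nilpotently on it, and so acts by zero if the object has no nilpotent endomorphisms. We apply this to the kernel. For more general statements see \cite{LO}.

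\begin{prop}\label{generic}
Assume that $\Phi$ is over $B$, where $f\colon X\to B$ and $g\colon Y\to B$ are fibrations. Then $R^1f_*\Q$ and $R^1g_*\Q$ are isomorphic variations of Hodge structure on a dense open subset of $B$.
\end{prop}
\textit{Proof}.
Let $U=\operatorname{Spec}A\subset B$ be a non-empty affine open subset. Put $X_U=f^{-1}(U)$ and $Y_U=g^{-1}(U)$, and let $\cE_U$ be the restriction of $\cE$ to $X_U\times Y_U$. Both $\Phi$ and $\Phi^{-1}$ preserve the subcategories of objects supported over $B\setminus U$. Hence $\cE_U$ defines an equivalence $\Phi_U\colon D(X_U)\to D(Y_U)$ of the quotient categories.

The convolution equivalence $D(X\times X)\to D(X\times Y)$ is linear over the first factor. Restricting it over $X_U$, and using $Z\cap(X_U\times Y)\subset X_U\times Y_U$, we obtain
$$\End(\cE_U)\cong H^0(X_U,\cO)=A.$$
For $t\in A$, the function $p_X^*f^*t-p_Y^*g^*t$ vanishes on the support of $\cE_U$. It therefore defines a nilpotent endomorphism of $\cE_U$, which is zero because $A$ is reduced. So $\Phi_U$ is $A$-linear.

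Let $F=\C(B)$. The category $D(X_F)$ is obtained from $D(X_U)$ by applying $\otimes_AF$ to the morphism spaces, and likewise for $Y$. Thus the smooth projective $F$-varieties $X_F$ and $Y_F$ are $F$-linearly derived equivalent. Derived equivalent smooth projective varieties over any field have reduced Picard varieties which are isogenous over that field, by the extension of \cite{PS} in \cite[Appendix]{Ho}. An isogeny $\Pic^0(X_F)\to\Pic^0(Y_F)$ spreads out over a dense open subset of $B$, and gives the required isomorphism. $\quad\square$

\subsection*{The action on cohomology}
Let $\Phi^H\colon H^*(X,\Q)\to H^*(Y,\Q)$ be the correspondence defined by $\ch(\cE)\sqrt{\operatorname{td}_{X\times Y}}$. It is bijective, and it preserves the parity of the degree and the difference $p-q$ of the Hodge indices \cite[Section 5.2]{Hu}. In other words, for $\epsilon\in\{0,1\}$ it is an isomorphism of the weight $\epsilon$ Hodge structures
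$$\mathbb H^\epsilon(X)=\bigoplus_{k\equiv\epsilon\ (2)}H^k(X,\Q)\left(\tfrac{k-\epsilon}{2}\right)$$
and $\mathbb H^\epsilon(Y)$. Here Tate twists only relabel the Hodge types.

For $v\in H^k(X,\C)$ put $v^\vee=(\sqrt{-1})^kv$, and extend linearly. Define
$$(v,w)_X=\int_Xv^\vee\cdot w .$$

\begin{lem}\label{coh}
We have $(\Phi^Hv,\Phi^Hw)_Y=(v,w)_X$. If $\Phi$ is over $B$ and $L$ is a line bundle on $B$, then $\Phi^H$ intertwines the cup products with $c_1(f^*L)$ and $c_1(g^*L)$.
\end{lem}
\textit{Proof}.
By (\ref{serre}), $\Phi^H$ intertwines the multiplications by $\ch(\omega_X)$ and $\ch(\omega_Y)$. Taking logarithms, it intertwines $c_1(X)$ and $c_1(Y)$. It also preserves the Mukai pairing $(v,e^{c_1(X)/2}w)_X$, by a theorem of C\u ald\u araru \cite[Proposition 5.44]{Hu}. The first claim follows.

The class of $\cE$ in the Grothendieck group is a combination of sheaves on the reduced scheme $Z$. The line bundles $p_X^*f^*L$ and $p_Y^*g^*L$ are isomorphic on $Z$. Hence
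$$\ch(\cE)\cdot p_X^*\ch(f^*L)=\ch(\cE)\cdot p_Y^*\ch(g^*L),$$
and we take logarithms again. $\quad\square$

\section{The perverse filtration and the Mukai pairing}

In this section we extract two families of derived invariants from a fibration. No condition on the fibers is needed here.

\subsection*{Hodge theory of maps}
Let $f\colon X\to B$ be a fibration with $\dim X=n$. Let $\eta$ be an ample class on $X$, and $\lambda$ the pull-back of an ample class on $B$. Put
$$M_f^i={}^p\mathcal H^i(\mathbf Rf_*\Q_X[n]).$$
The perverse filtration is defined by
$$F_iH^k(X)=\operatorname{Im}\bigl(H^{k-n}(B,{}^p\tau_{\le i}\mathbf Rf_*\Q_X[n])\to H^k(X,\Q)\bigr).$$
It is a filtration by Hodge substructures. By the decomposition theorem, its graded pieces are
$$V^{i,j}=\Gr^F_iH^{n+i+j}(X)=H^j(B,M^i_f).$$
The cup products induce commuting operators $\eta\colon V^{i,j}\to V^{i+2,j}$ and $\lambda\colon V^{i,j}\to V^{i,j+2}$. The subspaces $F_a$ and $F_b$ are orthogonal under the intersection pairing if $a+b<0$. So $\int_X$ induces a pairing between $V^{i,j}$ and $V^{-i,-j}$.

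For $i,j\ge0$ we put
$$P^{i,j}_f=\Ker\eta^{i+1}\cap\Ker\lambda^{j+1}\subset V^{-i,-j}.$$
This is a Hodge structure of weight $n-i-j$.

\begin{thm}\label{dcm}\emph{\textbf{\cite[Section 2.1]{dCM}}}
\begin{itemize}
\item[(i)] The maps $\eta^i\colon V^{-i,j}\to V^{i,j}$ for $i\ge0$, and $\lambda^j\colon V^{i,-j}\to V^{i,j}$ for $j\ge0$, are bijective. Consequently
$$\bigoplus_{i,j\in\mathbb Z}V^{i,j}=\bigoplus_{i,j\ge0}\ \bigoplus_{a=0}^{i}\ \bigoplus_{b=0}^{j}\eta^a\lambda^bP_f^{i,j}.$$
\item[(ii)] Let $w=n-i-j$, and let $C$ be the Weil operator, which acts by $(\sqrt{-1})^{p-q}$ on classes of type $(p,q)$. Then
$$H(\alpha,\beta)=(-1)^{w(w-1)/2}\int_X\eta^i\lambda^j\cdot C\alpha\cdot\bar\beta$$
is a positive definite Hermitian form on $P_f^{i,j}\otimes\C$.
\end{itemize}
\end{thm}

The sign in (ii) is that of the classical Hodge--Riemann relations in weight $w$.

\subsection*{Two derived invariants}
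Let $S$ be a simple Hodge structure of weight $\epsilon\in\{0,1\}$. For a Hodge structure $P$, let $P[S]$ be the sum of all its substructures which are isomorphic to Tate twists of $S$. We define
$$m_f^{i,j}(S)=\dim_\Q P^{i,j}_f[S].$$
This number vanishes unless $i\equiv n-j-\epsilon$ modulo $2$.

\begin{prop}\label{invariants}
Let $f\colon X\to B$ and $g\colon Y\to B$ be fibrations, and $\Phi$ an equivalence over $B$. Fix $j\ge0$ and $S$ as above. Then
\begin{equation}\label{dimension}
\sum_{i\ge0}(i+1)\,m^{i,j}_f(S)=\sum_{i\ge0}(i+1)\,m^{i,j}_g(S).
\end{equation}
If $n-j-\epsilon$ is even, we also have
\begin{equation}\label{signature}
\sum_{i\ \mathrm{even}}(-1)^{i/2}\,m^{i,j}_f(S)=\sum_{i\ \mathrm{even}}(-1)^{i/2}\,m^{i,j}_g(S).
\end{equation}
\end{prop}
\textit{Proof}.
We use the same ample class on $B$ for $X$ and for $Y$. By Lemma \ref{coh}, it is enough to express the left hand sides in terms of the Hodge structure $\mathbb H^\epsilon(X)$, its endomorphism $\lambda$, and the form $(\ ,\ )_X$.

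\begin{step}
The Hodge structure $Q=\bigoplus_{i\ge0}\bigoplus_{a=0}^i\eta^aP_f^{i,j}[S]$ is a subquotient of $\mathbb H^\epsilon(X)$ which is determined by $\lambda$, $j$ and $S$.
\end{step}
Define an increasing filtration on $\mathbb H^\epsilon(X)$ by
$$W_l=\bigoplus_{k\equiv\epsilon\ (2)}F_{l+k-n}H^k(X).$$
Since $\lambda$ preserves $F$ and raises the degree by two, we have $\lambda W_l\subset W_{l-2}$. Also
$$\Gr^W_l=\bigoplus_{i\equiv n-l-\epsilon\ (2)}V^{i,-l}.$$
By Theorem \ref{dcm} (i), the map $\lambda^l\colon\Gr_l^W\to\Gr^W_{-l}$ is bijective for $l\ge0$. These two properties characterize the weight filtration of a nilpotent endomorphism. Hence $W$ depends only on $\lambda$.

By Theorem \ref{dcm} (i) again, $Q$ is the $S$-isotypic component of
$$\Ker\bigl(\lambda^{j+1}\colon\Gr^W_j\to\Gr^W_{-j-2}\bigr).$$
This proves Step 1. Its dimension is the left hand side of (\ref{dimension}), so (\ref{dimension}) follows.

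\begin{step}
Assume that $n-j-\epsilon$ is even. Then the formula
$$h(u,v)=(\sqrt{-1})^{-\epsilon}\,(Cu,\lambda^j\bar v)_X\qquad(u,v\in W_j\otimes\C)$$
induces a Hermitian form on $Q\otimes\C$, whose signature is the left hand side of (\ref{signature}).
\end{step}
The orthogonality property of $F$ gives $(W_l,W_{l'})_X=0$ for $l+l'<0$. Hence $h$ descends to $\Gr_j^W\otimes\C$, and we restrict it to $Q\otimes \C$.

Take $\alpha\in P_f^{i,j}[S]\otimes\C$ and $\beta\in P_f^{i',j}[S]\otimes\C$. For reasons of degree, $h(\eta^a\alpha,\eta^{a'}\beta)=0$ unless $2(a+a')=i+i'$. If this equality holds and $i\ne i'$, then $a+a'>\min(i,i')$. In that case $\eta^{a+a'}$ kills $\alpha$ or $\beta$, and the value is again zero.

It remains to consider $i=i'$ and $a'=i-a$. Put $w=n-i-j$. The class $\eta^a\alpha$ has degree $w+2a$, so
\begin{align*}
h(\eta^a\alpha,\eta^{i-a}\beta)
&=(\sqrt{-1})^{\,w+2a-\epsilon}\int_X\eta^i\lambda^j\cdot C\alpha\cdot\bar\beta\\
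&=(\sqrt{-1})^{\,w^2-\epsilon}(-1)^aH(\alpha,\beta)\\
&=(-1)^aH(\alpha,\beta).
\end{align*}
The last equality holds because $w\equiv\epsilon$ modulo $2$ implies $w^2\equiv\epsilon$ modulo $4$.

Only even values of $i$ occur in $Q$, so $(-1)^a=(-1)^{i-a}$ and $h$ is Hermitian. For $a<i/2$, the summands with indices $a$ and $i-a$ are isotropic and dual to each other. Together they have signature zero. On the middle summand $\eta^{i/2}P_f^{i,j}[S]$, the form is definite of sign $(-1)^{i/2}$ by Theorem \ref{dcm} (ii). This proves Step 2.

Finally, $\Phi^H$ is defined over $\Q$ and commutes with $C$ and $\lambda$. It therefore preserves $h$, and (\ref{signature}) follows. $\quad\square$

\begin{cor}\label{reduce}
In the situation of Proposition \ref{invariants}, assume that the Hodge structures $H^j(B,M_f^{-i})$ and $H^j(B,M_g^{-i})$ are isomorphic for all $i\ge3$ and all $j$. Then they are isomorphic for all integers $i$ and $j$, and (\ref{goal}) holds.
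\end{cor}
\textit{Proof}.
By Theorem \ref{dcm} (i), we have in the Grothendieck group of Hodge structures
$$[P_f^{i,j}]=[V^{-i,-j}]-[V^{-i-2,-j}(-1)]-[V^{-i,-j-2}(-1)]+[V^{-i-2,-j-2}(-2)].$$
So the assumption gives $P_f^{i,j}\cong P_g^{i,j}$ for $i\ge3$.

Fix $j$ and $S$, and put $\delta_i=m_f^{i,j}(S)-m_g^{i,j}(S)$. Then $\delta_i=0$ for $i\ge3$. If $n-j-\epsilon$ is odd, then $\delta_0=\delta_2=0$, and (\ref{dimension}) reads $2\delta_1=0$. If $n-j-\epsilon$ is even, then $\delta_1=0$, and (\ref{dimension}) and (\ref{signature}) read
$$\delta_0+3\delta_2=0,\qquad\delta_0-\delta_2=0.$$
Thus all the $\delta_i$ vanish.

The Hodge structures $P_f^{i,j}$ and $P_g^{i,j}$ are semisimple of the same weight, so they are isomorphic for all $i,j\ge0$. By Theorem \ref{dcm} (i), the same holds for the graded pieces of the perverse filtrations. By semisimplicity, $H^k$ is isomorphic to the sum of its graded pieces. $\quad\square$

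\section{Hodge structures of mild fibrations}

We now verify the assumption of Corollary \ref{reduce} for mild fibrations. We use the following results of Saito \cite{Sa1,Sa2}.
\begin{itemize}
\item The perverse sheaf $M_f^i$ underlies a polarizable pure Hodge module. The induced Hodge structure on $H^j(B,M^i_f)$ is that of $V^{i,j}$.
\item This Hodge module is a direct sum of Hodge modules with strict support on irreducible closed subsets of $B$. For $i\ge0$ we have $M_f^{-i}\cong M_f^i(i)$.
\item A polarizable pure Hodge module with strict support $T$ is the intermediate extension $\mathrm{IC}_T(\mathcal V)$ of a variation of Hodge structure $\mathcal V$ on a dense open subset of $T$. It is determined by $\mathcal V$.
\end{itemize}
In particular, if $d=n-\dim B$, the summand of $M_f^i$ with strict support $B$ is $\mathrm{IC}_B(R^{d+i}f_*\Q)$.

\subsection*{The supports}
The dimension count in the next lemma is the classical argument of Goresky and MacPherson.

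\begin{lem}\label{support}
If $f$ is mild, then $M_f^{-i}=\mathrm{IC}_B(R^{d-i}f_*\Q)$ for all $i\ge3$.
\end{lem}
\textit{Proof}.
Suppose that for some $i\ge3$, the Hodge module $M_f^{-i}$ has a non-zero summand with strict support $T\subsetneq B$. Then so does $M^i_f$. Put $t=\dim T$, and let $b\in T$ be a general point. The decomposition theorem and proper base change give
\begin{equation}\label{stalk}
H^{k}(X_b,\Q)\cong\bigoplus_l\mathcal H^{k-n-l}(M_f^l)_b .
\end{equation}
Our summand of $M_f^i$ has a non-zero stalk at $b$ in degree $-t$. So it contributes a non-zero direct summand to $H^{n+i-t}(X_b,\Q)$. Therefore
\begin{equation}\label{bound}
2\dim X_b+t\ge n+i\ge n+3 .
\end{equation}
Thus condition (i) of Definition \ref{mild} fails for $T$, and condition (ii) must hold.

We then have $d=4$ and $t=n-5$. Since $f^{-1}(T)\ne X$, we have $\dim X_b=4$, and (\ref{bound}) forces $i=3$. Hence $M_f^3$ contributes a non-zero direct summand to $H^8(X_b,\Q)$.

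On the other hand, $M_f^4$ contains $\mathrm{IC}_B(R^8f_*\Q)$ as a direct summand. As a perverse sheaf this is the intersection complex of $B$, whose stalk in degree $-\dim B=4-n$ is non-zero at every point. By (\ref{stalk}), it contributes another non-zero direct summand to $H^8(X_b,\Q)$. But this space is one dimensional, because $X_b$ is irreducible of dimension four. This is a contradiction. $\quad\square$

\subsection*{Proofs of the main results}

\textit{Proof of Theorem \ref{main2}}.
The two fibrations have the same relative dimension $d\le4$. For $i\ge3$, Lemma \ref{support} gives
$$M_f^{-i}=\mathrm{IC}_B(R^{d-i}f_*\Q),\qquad M_g^{-i}=\mathrm{IC}_B(R^{d-i}g_*\Q),$$
where $d-i\le1$. If $d-i<0$, both are zero. If $d-i=0$, both variations are the constant one $\Q$. If $d-i=1$, the variations are isomorphic on a dense open subset by Proposition \ref{generic}.

Hence $M_f^{-i}\cong M_g^{-i}$ as Hodge modules for all $i\ge3$. Their cohomology groups are then isomorphic Hodge structures, and Corollary \ref{reduce} completes the proof. $\quad\square$

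\vspace{5mm}

\noindent\textit{Proof of Theorem \ref{main1}}.
By Lemmas \ref{base} and \ref{stein}, the Stein factorizations of $f_0$ and $g_0$ give fibrations $f\colon X\to B$ and $g\colon Y\to B$ such that the equivalence is over $B$. Their fibers have dimension at most three.

Let $T\subsetneq B$ be an irreducible closed subset and $b\in T$ a general point. Then $\dim X_b+\dim T\le n-1$, so
$$2\dim X_b+\dim T\le 3+(n-1)=n+2.$$
Thus $f$ is mild, and so is $g$. Now apply Theorem \ref{main2}. $\quad\square$

\vspace{5mm}

In dimension six, the condition of Definition \ref{mild} takes a simple form.

\begin{cor}
Let $X$ and $Y$ be derived equivalent smooth projective sixfolds. Assume that $\omega_X$ or $\omega_X^{-1}$ is semiample of Iitaka dimension at least three. If neither of the two associated fibrations contracts a divisor to a curve or a point, then (\ref{goal}) holds.
\end{cor}
\textit{Proof}.
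By Lemmas \ref{base} and \ref{stein}, the equivalence is over the common base $B$, and we have $d\le3$. Let $T\subsetneq B$ be irreducible of dimension $t$, and let $k$ be the dimension of the general fiber over $T$. Then $k+t\le5$. So $2k+t\ge9$ is possible only for $(k,t)=(4,1)$ or $(5,0)$, and both cases are excluded by the assumption. Hence the two fibrations are mild, and Theorem \ref{main2} applies. $\quad\square$

\end{document}
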